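\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{mainconj}{Conjecture}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ort}{O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\bC{\mathbb C}\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\bQ{\mathbb Q}\def\bT{\mathbb T}

\begin{document}

\title[Oka hyperk\"ahler manifolds]{Hyperk\"ahler manifolds in Beauville's two series are Oka}
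\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact hyperk\"ahler manifold deformation equivalent to a Hilbert scheme of points on a K3 surface, or to a generalized Kummer variety, is Oka. There is no restriction on the dimension, the projectivity or the Picard number. For an arbitrary deformation type with $b_2\geq5$, the Oka fibers form a dense $G_\delta$ subset of every local Kuranishi space. If $b_2\geq8$, every member whose period plane contains exactly one rational line is Oka. The main tool is a persistence theorem for complete Lagrangian leaves which needs no Diophantine condition.
\end{abstract}

\maketitle

\section{Introduction}

A complex manifold $Y$ is called \emph{Oka} when, for all $m$, maps to $Y$ that are holomorphic near a compact convex subset of $\bC^m$ are uniform limits on that subset of entire maps. By the work of Forstneri\v c, this is the condition under which maps from Stein manifolds to $Y$ satisfy the Oka principle \cite{F}.

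Manifolds with trivial canonical bundle have only recently entered this theory. Xie and Zhao \cite{XZ} found the first Oka K3 surfaces and proved that they form a dense $G_\delta$ set in every local Kuranishi family. They also constructed some projective Oka hyperk\"ahler fourfolds, and conjectured that all K3 surfaces are Oka. The conjecture was proved by OpenAI \cite{OAI}. An, Du, Guo, Wang and Xie \cite{ADGWX} developed the analytic part of that proof into a local criterion valid in all dimensions, and applied it to many moduli spaces, including Hilbert schemes of certain surfaces \cite{ADGWX2}. To our knowledge, no open set of deformations of a hyperk\"ahler manifold of dimension at least four was known to consist of Oka manifolds.

Here a \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. The known deformation types are two infinite series, due to Beauville, and two examples of O'Grady in dimensions $6$ and $10$. We settle both series.

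\begin{mainthm}\label{thmA}
Let $n\geq1$. Every hyperk\"ahler manifold deformation equivalent to the Hilbert scheme of $n$ points on a K3 surface, or to a generalized Kummer variety of dimension $2n$, is Oka.
\end{mainthm}

The case $n=1$ is the theorem of \cite{OAI}. For $n\geq2$ the result covers the Fano variety of lines of every smooth cubic fourfold, all smooth double EPW sextics, and the very general deformations, which contain no curves or divisors. In particular these manifolds are dominable by $\bC^{2n}$ at every point. The Oka property passes to products and to unramified quotients \cite{F}. So it also holds for every compact K\"ahler manifold with $c_1=0$ whose Beauville--Bogomolov factors are tori or belong to the two series.

Part of the argument is independent of the deformation type. Let $q$ be the integral Beauville--Bogomolov--Fujiki form, of signature $(3,b_2-3)$. The \emph{period plane} $P_X\subset H^2(X,\bR)$ is spanned by $[\re\sigma]$ and $[\im\sigma]$.

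\begin{mainthm}\label{thmB}
Let $X$ be a hyperk\"ahler manifold of any deformation type.
\begin{enumerate}
\item If $b_2(X)\geq5$, the Oka fibers of a local Kuranishi family of $X$ form a dense $G_\delta$ subset of the base.
\item If $b_2(X)\geq8$ and $P_X\cap H^2(X,\bQ)$ has dimension one, then $X$ is Oka.
\end{enumerate}
\end{mainthm}

Both parts apply to O'Grady's types, and the first extends the density theorem of \cite{XZ} to every known type. The natural final statement is the following.

\begin{mainconj}
Every hyperk\"ahler manifold is Oka.
\end{mainconj}

We do not prove it. For O'Grady's types, the cases left open are among those in which $P_X\cap H^2(X,\bQ)$ has dimension zero or two.

\section{Strategy and plan}

We divide the proof according to the dimension of $P_X\cap H^2(X,\bQ)$. This trichotomy comes from Verbitsky's classification of orbit closures \cite{V1,V2}. Period dynamics was brought into Oka theory in \cite{XZ}. The plan of finding an open set of Oka periods, and a relatively open set among the planes containing each rational vector, is that of \cite{OAI}. So is the use of a conserved imaginary action in the second case.

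Section~\ref{sec:local} recalls the local criterion of \cite{ADGWX}. It reduces the problem to finding locally biholomorphic maps $\bC^n\times\Delta^n\to X$ in two transverse directions. For K3 surfaces, \cite{OAI} builds such maps by sewing chains of annuli. In higher dimension a chain has a transverse holonomy that one period no longer controls. In Section~\ref{sec:persist} we deform entire Lagrangian leaves instead. The equation $\sigma|_L=0$ is in divergence form, so it is solved by an operator of order zero, like the Beltrami equation, and no small divisors occur. It is overdetermined when $n\geq2$, and the surplus equations follow from $\sigma^{n+1}=0$. Levi-flat tori in K3 surfaces were obtained earlier under a Diophantine condition by Koike and Uehara \cite{KU}, and combined with Ratner's theory by Lequen \cite{Leq}.

We apply this in two settings. The first uses the flat open part of a special member of each series; we have no such model for O'Grady's types. The second uses what we call a real neck of a Lagrangian fibration. Section~\ref{sec:degen} finds real necks in maximal degenerations of any deformation type. Section~\ref{sec:max} treats rational period planes by algebraic geometry, and Section~\ref{sec:periods} finishes the proofs. We never assume that the Oka property is a bimeromorphic invariant.

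\section{Strips, discs and the Oka locus}\label{sec:local}

\subsection{The local criterion}
Let $Y$ be a complex manifold, and write $\Delta_r$ for the disc of radius $r$, with $\Delta=\Delta_1$. Following \cite{ADGWX}, let $G_Y$ be the open set of points $x$ with this property. There are a neighborhood $V$ of $x$, radii $R_\nu\to\infty$ and finitely many sequences of holomorphic maps
\[
h_{j,\nu}:V\times\Delta_{R_\nu}\to Y,\qquad h_{j,\nu}(y,0)=y,
\]
which converge on a fixed set $V\times\Delta_\varepsilon$ to maps $h_j$ whose velocities $\partial_\zeta h_j(x,0)$ span $T_xY$.

Plane discs below are closed Jordan discs with piecewise smooth boundary. An open set $V\subset Y$ is a \emph{witness} if the following holds. Let $D'$ be obtained from a disc $D$ by attaching a disc along a proper boundary arc, and let $Q_0\Subset Q$ be closed polydiscs. Then every holomorphic map from a neighborhood of $D\times Q$ to $V$ is a uniform limit on $D\times Q_0$ of maps to $Y$ holomorphic near $D'\times Q_0$. This notion was introduced in \cite[Def.~2.1]{OAI}.

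\begin{thm}[{\cite[Th.~1.3, Th.~1.9, \S3 and Appendix]{ADGWX}}]\label{thm:LAP}
A connected manifold $Y$ is Oka if $G_Y$ contains the complement of a proper analytic subset. Every point of $G_Y$ has a witness neighborhood.
\end{thm}

We use the standard gluing of sprays in the following form.

\smallskip
\noindent(G) \emph{Let $K\subset\bC$ be a disc, possibly with disjoint arcs attached, and let $E$ be a disc meeting $K$ in a proper arc $\gamma$ of $\partial E$. If $f$ is holomorphic near $K\times Q$ and $f(\gamma\times Q)$ lies in a witness, then $f$ is a uniform limit on $K\times Q_0$ of maps holomorphic near $(K\cup E)\times Q_0$.}
\smallskip

\noindent Indeed, one applies the witness property near $\gamma$ to a dominating local spray over $f$, with the spray variables as extra parameters, and glues the result to the original spray \cite[Lem.~2.3--2.5]{ADGWX}.

When $\dim Y=2n$, a \emph{strip} is a locally biholomorphic map $F:\bC^n\times\Delta^n\to Y$, and its \emph{core} is $F(\cdot,0)$. The next lemma is proved for surfaces in \cite[\S2]{OAI}; we adapt the argument.

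\begin{lem}\label{lem:prop}
\begin{enumerate}
\item If $\phi$ is holomorphic near $\overline\Delta$ and $\phi(\partial\Delta)\subset G_Y$, then $\phi(0)\in G_Y$.
\item A core which meets $G_Y$ is contained in $G_Y$.
\item A point where two cores meet transversally belongs to $G_Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use only that $\phi(\partial\Delta)$ is covered by witnesses. Choose $f(\zeta,p)$ with $f(\zeta,0)=\phi(\zeta)$ such that each $f(\zeta,\cdot)$ is a local chart. Put $f_j(\zeta,p)=f(\zeta,p+\varepsilon\zeta e_j)$, where $e_0=0$ and the other $e_j$ form a basis. The velocities $\partial_\zeta f_j(0,0)$ span $T_{\phi(0)}Y$. If $\varepsilon$ and $Q$ are small, the circle splits into at least two arcs $J$ with each $f_j(J\times Q)$ in a witness.

Fix $R>1$, and attach to $\overline\Delta$ radial segments out to radius $R$ at the ends of these arcs. By Mergelyan's theorem there is a polynomial $\psi$ close, on this set, to the radial retraction onto $\overline\Delta$. The map $f_j(\psi(\zeta),p)$ sends the two sides and the inner arc of each sector into a witness. Fill the sectors one at a time by (G). Thus $f_j$ is a limit on $\overline\Delta\times Q_0$ of maps $f_{j,\nu}$ holomorphic near $\overline\Delta_\nu\times Q_0$. The maps $h_{j,\nu}(y,\zeta)=f_{j,\nu}(\zeta,f_{j,\nu}(0,\cdot)^{-1}(y))$ show that $\phi(0)\in G_Y$. Taking $\phi$ constant, we see that every witness is contained in $G_Y$.

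(2) Suppose that $F(\Delta_\varepsilon^n\times\Delta_\varepsilon^n)$ is a witness and that $F$ is injective on $(c+\Delta^n_\varepsilon)\times\Delta^n_\varepsilon$. We show that the image of the latter set is a witness. Write a map from $D\times Q$ to this image as $F\circ(g_1,g_2)$. Choose a crosscut $\gamma$ of $D'$, disjoint from $D$, so close to $D$ that $g_2$ is defined with values in $\Delta_\varepsilon^n$ on the part $K\supset D$ which it cuts off. By the Oka--Weil theorem there is a polynomial map $\tilde g_1$ close to $g_1$ on $D\times Q$ and close to $0$ on $\gamma\times Q$. Apply (G) to $F\circ(\tilde g_1,g_2)$.

(3) Use the translations of $\bC^n$ in the two strips.
\end{proof}

\subsection{Families}
Let $(X_0,\sigma_0)$ be a hyperk\"ahler manifold of dimension $2n$ with a symplectic form. By the local Torelli theorem, the small deformations $(X_t,\sigma_t)$ are parametrized by $t=[\sigma_t]-[\sigma_0]$. We trivialize the family smoothly, so that $\sigma_t-\sigma_0=O(|t|)$ in every $C^k$ norm. Fix a set $\mathcal T$ of parameters. Let $G_\infty\subset X_0$ be the open set of points having a neighborhood contained in $G_{X_t}$ for all sufficiently small $t\in\mathcal T$.

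\begin{lem}\label{lem:limit}
If a holomorphic disc in $X_0$ has its boundary in $G_\infty$, then its center is in $G_\infty$. If $G_\infty$ contains the complement of a proper analytic subset, then $X_t$ is Oka for all small $t\in\mathcal T$.
\end{lem}

\begin{proof}
Thicken the disc to a map $f(\zeta,p)$ as above. Its graph has a Stein neighborhood, so $f$ deforms to holomorphic maps $f_t$ into $X_t$ \cite[Lem.~2.7]{OAI}. For small $p$ and $t\in\mathcal T$, the discs $f_t(\cdot,p)$ have boundary in $G_{X_t}$, and their centers cover a fixed neighborhood of $f(0,0)$. Apply Lemma~\ref{lem:prop}(1). Every point of a proper analytic subset is the center of a disc whose boundary avoids the subset. Hence $G_\infty=X_0$ in the second assertion, and we conclude by compactness.
\end{proof}

\section{Persistence of Lagrangian leaves}\label{sec:persist}

In this section $t\to0$. A differential form is $o(1)$ if it tends to zero uniformly together with each of its derivatives. Constants $C$ do not depend on $t$.

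\subsection{The nonlinear problem}
We start with some linear algebra.

\begin{lem}\label{lem:symbol}
Let $\xi\neq0$ be a real covector on $\bC^n$. Exterior multiplication by $\xi$ is injective on $\Lambda^{1,0}$. If a complex $2$-form $\omega$ satisfies $\xi\wedge\omega=0$, $\omega\perp\xi\wedge\Lambda^{1,0}$ and $\omega^{0,2}=0$, then $\omega=0$.
\end{lem}

\begin{proof}
No nonzero multiple of $\xi$ has type $(1,0)$, which gives the first claim. For the second, write $\omega=\xi\wedge\eta$. From $\omega^{0,2}=0$ we get $\eta^{0,1}=c\,\xi^{0,1}$. So $\omega=\xi\wedge(\eta-c\xi)$ lies in $\xi\wedge\Lambda^{1,0}$, and it vanishes.
\end{proof}

Let $N$ be a manifold foliated by leaves of real dimension $2n$. All forms on $N$, and the operator $d$, are taken along the leaves. Let $\vartheta_1,\dots,\vartheta_n$ be complex $1$-forms whose real and imaginary parts form a coframe. They define a metric, which we assume complete on the leaves, and a decomposition of forms into types. These data may depend on $t$. We need a Banach algebra $\mathcal A$ of functions on $N$ and a space $\mathcal K$ of closed $2$-forms, in one of two settings.
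\begin{enumerate}
\item[(I)] $N$ is a torus of dimension $3n$ with linear foliation and constant $\vartheta_j$. We take the Sobolev space $\mathcal A=H^{2n+3}(N)$, and $\mathcal K=0$.
\item[(II)] $N$ is a single leaf of uniformly bounded geometry with a free action of $\bT=(\bR/\bZ)^n$. We take the H\"older space $\mathcal A=C^{2,1/2}_b(N)$. The space $\mathcal K$ consists of the closed forms with coefficients in $\mathcal A$ pulled back from $N/\bT$.
\end{enumerate}
Write $\|\cdot\|$ for the norm of $\mathcal A$. Let $\mathcal U$ be the space of maps $u:N\to\bC^n$ with $\|u\|+\|du\|<\infty$, and $\mathcal Z$ the space of $1$-forms with $\|\gamma\|+\|d\gamma\|<\infty$. Put $u\cdot\vartheta=\sum u_j\vartheta_j$. The linear input is the following condition.

\smallskip
\noindent(L) \emph{There is a linear map $\mathcal S:\mathcal Z\to\mathcal U$ of norm at most $C$ such that, for all $\gamma\in\mathcal Z$ and $\kappa\in\mathcal K$, the form $\omega=d(\mathcal S\gamma\cdot\vartheta+\gamma)+\kappa$ satisfies $\|\omega\|\leq C\|\omega^{0,2}\|$.}

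\begin{prop}\label{prop:persist}
Assume \textup{(L)}. Let $\Psi:N\times\Delta^n\to X_t$ be a smooth map which is a local diffeomorphism on the product of each leaf with $\Delta^n$. Suppose that on these products, for some $r=r(t)>0$,
\begin{equation}\label{eq:tube}
r^{-1}\Psi^*\sigma_t=d(w\cdot\vartheta+\beta)+\kappa,
\end{equation}
where $w\in\Delta^n$, the forms $\kappa,d\vartheta_j$ lie in $\mathcal K$, and $\beta,\kappa,d\vartheta_j$ are $o(1)$. Then, for small $t$, each point $\Psi(p,0)$ lies on the core of a strip in $X_t$. This core is the image of the graph, over the leaf through $p$, of a function tending to zero in $C^1$.
\end{prop}

\begin{proof}
For $c\in\Delta^n_{1/2}$ and small $u\in\mathcal U$, let $\Gamma(p)=(p,c+u(p))$. The coefficients of $\Gamma^*\beta$ and of $d\Gamma^*\beta=\Gamma^*d\beta$ depend only on $c+u$ and $du$. Hence $(c,u)\mapsto\Gamma^*\beta$ is a smooth map to $\mathcal Z$, and on a fixed ball it tends to zero with its first derivative. By the contraction principle the equation $u=\mathcal S\Gamma^*\beta$ has a solution $u_c$, smooth in $c$, such that $u_c$ and $\partial_cu_c$ tend to zero in $\mathcal U$.

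Let $\tau=r^{-1}\Psi^*\sigma_t$ and $\omega=\Gamma^*\tau$, with $u=u_c$. Then
\[
\omega=d(u_c\cdot\vartheta+\Gamma^*\beta)+\kappa+c\cdot d\vartheta,
\]
so $\|\omega\|\leq C\|\omega^{0,2}\|$ by (L). Now contract the identity $\tau^{n+1}=0$ with the $n$ vector fields $Y_j=\partial/\partial\re w_j$. Every resulting term keeps at least one factor $\tau$. Since $\iota_{Y_j}\tau=\vartheta_j+o(1)$ and $\tau(Y_i,Y_j)=o(1)$, we obtain
\[
\tau\wedge(\vartheta_1\wedge\dots\wedge\vartheta_n+o(1))=0.
\]
Pulling back by $\Gamma$ gives $\|\omega^{0,2}\|\leq o(1)\|\omega\|$. Therefore $\omega=0$ for small $t$.

A real $2n$-plane on which $\sigma_t$ vanishes is complex \cite{Hit}. Indeed it is Lagrangian for $\re\sigma_t$, and $\re\sigma_t(ix,y)=-\im\sigma_t(x,y)=0$ on it. So our graphs are complex Lagrangian. It remains to parametrize them holomorphically.

Let $L$ be the universal cover of a leaf. The map $\Phi(p,c)=\Psi(p,c+u_c(p))$ is a $C^2$ local diffeomorphism on $L\times\Delta^n_{1/2}$. Give this product the complex structure pulled back from $X_t$ and the form $\tau'=r^{-1}\Phi^*\sigma_t$. Regard $y\in\bC^n$ as a constant real vector field on the second factor, and let $\theta_y$ be the restriction of $\iota_y\tau'$ to a slice $L_c=L\times\{c\}$. It is closed, because $\tau'$ is closed and vanishes on all slices. It has type $(1,0)$, so it is holomorphic. Moreover $\theta_y-y\cdot\vartheta$ is uniformly small compared with $|y|$. Thus $\theta_{e_1},\dots,\theta_{e_n}$ form a closed holomorphic coframe with complete flat metric, and their primitives identify $L_c$ with $\bC^n$. Every $\theta_y$ is bounded, hence constant by Liouville's theorem.

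The form $\tau'$ identifies the normal bundle of $L_c$ with its cotangent bundle, complex linearly, and sends $y$ to $\theta_y$. Consequently the complex structure induced on the parameter directions by the normal space at $p\in L_c$ does not depend on $p$. So if we identify a neighborhood of $c$ with a small holomorphic transversal $\Sigma\simeq\Delta^n$, the projection to $\Sigma$ is holomorphic. The Hamiltonian fields of the coordinates of $\Sigma$ are tangent to the slices and constant in their flat coordinates. Their flows, starting on $\Sigma$, define a strip with core $\Phi(L_c)$. Finally, for given $p$, the equation $c=-u_c(p)$ has a solution $c=o(1)$ by contraction.
\end{proof}

\subsection{Flat models}
Let $A$ be a complex torus of dimension two, $\Kum(A)$ its Kummer surface and $K_n(A)$ its generalized Kummer variety of dimension $2n$.

\begin{prop}\label{prop:flat}
Every sufficiently small deformation of $X_0=\Kum(A)^{[n]}$ or $X_0=K_n(A)$ is Oka.
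\end{prop}

\begin{proof}
In the first case let $R=\bZ^n$ and let $W$ be the group of signed permutations. In the second let $R$ be the root lattice $A_n$ and $W=\mathfrak S_{n+1}$. Put $T=A\otimes R$. Then $X_0$ is a resolution of $T/W$. The locus $T^\circ$ where $W$ acts freely is given by $\lambda(x)\neq0$ for $\lambda$ in a finite set $\mathcal R$ of homomorphisms $T\to A$. These are $x_i\pm x_j$ and $2x_i$ in the first case, and $x_i-x_j$ in the second. We have a locally biholomorphic map $\rho:T^\circ\to X_0$.

As $T\setminus T^\circ$ has complex codimension two, $H^2(T^\circ,\bC)=H^2(T,\bC)$. The representation $R_\bR$ is absolutely irreducible, with an invariant scalar product $b$. So the $W$-invariant classes are those of the forms $\eta\otimes b$, where $\eta$ is a constant $2$-form on $A$. Hence $\rho^*\sigma_t-\eta_t\otimes b$ is exact for a unique $\eta_t$. Here $\eta_t\to\eta_0$, the form $\eta_0$ is holomorphic symplectic, and $\rho^*\sigma_0=\eta_0\otimes b$ by Hartogs' theorem.

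Let $x\in T^\circ$, and let $\chi:A\to\bR/\bZ$ be a character vanishing at no $\lambda(x)$. Let $A_\chi$ be the identity component of its kernel. The torus $N=x+A_\chi\otimes R$ has dimension $3n$ and lies in $T^\circ$. On the real $3$-space $\ker d\chi$, the kernels of $\re\eta_t$ and $\im\eta_t$ are lines. For $t=0$ they span the unique complex line $\mathfrak l_0\subset\ker d\chi$. For small $t$ they span a nearby plane $\mathfrak l_t$, on which $\eta_t$ vanishes. Foliate $N$ by the translates of $\mathfrak l_t\otimes R$.

Choose linear coordinates with $\eta_0\otimes b=\sum dw_j\wedge dz_j$ and $\mathfrak l_0\otimes R=\{w=0\}$. Put $\vartheta_j=dz_j$ and $\Psi(p,w)=\rho(p+(0,rw))$ for a fixed small $r$. The constant form $\eta_t\otimes b$ vanishes on the leaves. Its pullback, divided by $r$, is therefore $d(w\cdot\vartheta+\beta')$, with $\beta'$ linear in $w$ and $o(1)$. The exact form $\rho^*\sigma_t-\eta_t\otimes b=o(1)$ has a primitive $o(1)$ on a tubular neighborhood of $N$. This proves \eqref{eq:tube} with $\kappa=0$.

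To prove (L), expand in Fourier series on $N$. Let $\xi$ be the restriction of a frequency to the leaves. If $\xi=0$, take $\hat u=0$. Otherwise let $\hat u$ minimize $|\xi\wedge(\hat u\cdot\vartheta+\hat\gamma)|$. Lemma~\ref{lem:symbol} and compactness of the unit sphere give
\[
|\hat u|\leq C|\hat\gamma|,\qquad |\xi||\hat u|\leq C|\xi\wedge\hat\gamma|,\qquad |\hat\omega|\leq C|\hat\omega^{0,2}|,
\]
where $\hat\omega=i\xi\wedge(\hat u\cdot\vartheta+\hat\gamma)$. The constants do not depend on the size of $\xi$. So $\mathcal S\gamma=u$ satisfies (L).

By Proposition~\ref{prop:persist}, applied uniformly to nearby translates of $N$, every point near $\rho(x)$ lies on a core in $X_t$ almost tangent to $d\rho(\mathfrak l_0\otimes R)$. If two characters with different lines $\mathfrak l_0$ are available at $x$, then $\rho(x)\in G_\infty$ by Lemma~\ref{lem:prop}(3).

Choose $3|\mathcal R|+2$ characters with distinct lines, any four of them linearly independent. There is $k\geq1$ such that a point killed by four of them is $k$-torsion. If no $\lambda(x)$ is $k$-torsion, at least two of the characters are available at $x$. Thus $G_\infty$ contains the complement of a proper analytic subset, and Lemma~\ref{lem:limit} applies.
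\end{proof}

\subsection{Real necks}
Let $\pi:X_0\to B$ be a Lagrangian fibration, and let $B^\circ$ be the set of smooth points of $B$ over which $\pi$ is smooth. The fibers $F$ over $B^\circ$ are abelian varieties. The image of $H^2(X_0,\bR)\to H^2(F,\bR)$ is the line spanned by a polarization \cite[Lem.~2.2]{Mat}.

Let $O\to B^\circ$ be locally biholomorphic and put $V=O\times_BX_0$. Suppose that $a_1,\dots,a_n$ are sections over $O$ of the local system $H_1(F,\bZ)$ which form a basis of a primitive sublattice, isotropic for the polarization. We view them as vertical vector fields with flows of period one. They are independent over $\bC$, and they generate a free action of $\bT$ on $V$ preserving $\sigma_0$. The action forms $\alpha_j=-\iota_{a_j}\sigma_0$ come from a closed holomorphic coframe on $O$. We call these data a \emph{real neck} if $\im\alpha=d\mu$ for a proper map $\mu$ from $O$ onto an open ball in $\bR^n$.

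\begin{prop}\label{prop:neck}
Suppose that $X_0$ has Lagrangian fibrations $\pi,\pi'$, each with a real neck, such that $(\pi,\pi'):X_0\to B\times B'$ is finite. Then $X_t$ is Oka for all small $t$ with $\im t=0$.
\end{prop}

\begin{proof}
\emph{Step 1: approximate leaves.} Work on the neck of $\pi$, over a slightly smaller ball, and let $\Av$ denote averaging over $\bT$. The forms $\alpha_j^t=-\iota_{a_j}\Av\sigma_t$ are closed, invariant and tend to $\alpha_j$. Up to sign, $\alpha_j^t(a_k)$ is the period of $\sigma_t$ on a $2$-torus in a $\bT$-orbit. It vanishes because $[\sigma_t]|_F$ is a multiple of the polarization. Thus $\bigcap\ker\alpha^t_j$ is a foliation $\mathcal F_t$ whose leaves are $\bT$-invariant, and $\mathcal F_t$ tends to the fibration.

As $\im t=0$, we have $\im(\sigma_t-\sigma_0)=d\nu$ with $\nu=O(|t|)$. Hence $\im\alpha_j^t=d\bigl(\mu_j+(\Av\nu)(a_j)\bigr)$. The leaves through points over a still smaller ball therefore stay in a fixed compact set. Let $N$ be any such leaf.

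Choose an invariant complex complement to the vertical tangent bundle. Let $\vartheta_j$ vanish on this complement and restrict on each fiber to the holomorphic forms with $\vartheta_j(a_k)=\delta_{jk}$. On $N$ we have $d\vartheta_j=o(1)$ and $d\vartheta_j\in\mathcal K$. For $w\in\bC^n$ let $Y_w$ be the real vector field in the complement with $\alpha^t(Y_w)=w$. Put $r=|t|^{1/2}$ and $\Psi(p,w)=\exp(rY_w)(p)$. This map is equivariant and $\Psi^*\alpha^t=r\,dw$. So
\[
\kappa_1=r^{-1}\Psi^*\Av\sigma_t-d(w\cdot\vartheta)
\]
is closed, invariant and annihilated by the $a_j$. On $N$, the forms $\Av\sigma_t$ and $\iota_{Y_w}\Av\sigma_t-w\cdot\vartheta$ are $O(|t|)$, since they vanish for $t=0$. Taylor expansion in $r$ gives $\kappa_1=O(r+|t|/r)$. By the Poincar\'e lemma in $w$, it is the sum of $\kappa=\kappa_1|_{w=0}\in\mathcal K$ and the differential of a form $o(1)$. Finally, $\sigma_t-\Av\sigma_t$ has a primitive $O(|t|)$, by the homotopy formula for averaging. This proves \eqref{eq:tube}.

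\emph{Step 2: the linear estimate.} Put $Du=d(u\cdot\vartheta)$, with formal adjoint $D^*$, and let $\nabla$ differentiate components in the coframe. Let $\mathcal P$ be one of the invariant operators
\[
(1-s)D^*D+s(\nabla^*\nabla+1)\quad(0\leq s\leq1),\qquad
\omega\mapsto(d\omega,D^*\omega,\nabla\omega^{0,2}),
\]
and let $m$ be its order. By Lemma~\ref{lem:symbol} its principal symbol is injective. We claim that for small $t$
\begin{equation}\label{eq:apriori}
\|f\|_{C^{m+1,1/2}}\leq C\|\mathcal Pf\|_{C^{1,1/2}}\qquad\text{whenever }\Av f=0 .
\end{equation}
By Schauder's estimate this holds with $C\|f\|_{C^0}$ added on the right. If the claim failed, we would have $t_k\to0$ and $f_k$ of norm one with $\mathcal Pf_k\to0$ and $|f_k(p_k)|\geq c>0$. Around $p_k$ the leaves converge, along a subsequence, to a fiber of $\pi$, covered by $\bC^n/\bZ^n$ with $\vartheta=dz$. We obtain a bounded nonzero $f$ on this cylinder with $\Av f=0$. It solves a constant coefficient system whose full symbol is injective at every $\xi\neq0$. The Fourier transform of its lift to $\bC^n$ is supported at the origin. So $f$ is constant, hence zero, a contradiction.

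The scalar operator $\nabla^*\nabla+1$ is invertible on bounded H\"older spaces. By \eqref{eq:apriori} and the method of continuity, $D^*D$ is invertible on functions of average zero, with a uniform bound. Define $\mathcal S\gamma=u^0+u^1$ by
\[
u^0_j=-(\Av\gamma)(a_j),\qquad \Av u^1=0,\qquad D^*Du^1=-D^*(1-\Av)d\gamma .
\]
Since $du^0_j=\iota_{a_j}\Av d\gamma$, this is a bounded map $\mathcal Z\to\mathcal U$. Let $\omega$ be as in (L). The form $\Av\omega$ is annihilated by the $a_j$. It is thus a combination of the $\im\vartheta_j\wedge\im\vartheta_k$, and is determined pointwise by its $(0,2)$-part. The form $(1-\Av)\omega$ is killed by $d$ and $D^*$, so \eqref{eq:apriori} bounds it by its $(0,2)$-part. This proves (L).

\emph{Step 3: spreading.} Let $\mathcal T=\{\im t=0\}$. By Proposition~\ref{prop:persist} there is a nonempty open set $O_1\subset B^\circ$ with the following property. If $x_t\to x\in\pi^{-1}(O_1)$, then $x_t$ lies on a core in $X_t$ whose tangent space tends to $\ker d\pi_x$, and every point of the fiber through $x$ is a limit of points of these cores. The same holds for $\pi'$ over an open set $O_1'$.

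The finite map $(\pi,\pi')$ is surjective. Points over $O_1\times O_1'$ where it is unramified belong to $G_\infty$ by Lemma~\ref{lem:prop}(3). Shrink $O_1$ and $O_1'$ so that every fiber over them contains such a point. By Lemma~\ref{lem:prop}(2), $G_\infty$ then contains $\pi^{-1}(O_1)$ and $\pi'^{-1}(O_1')$. In particular it meets every fiber of $\pi$.

The set $\Omega=\{b\in B^\circ\mid\pi^{-1}(b)\subset G_\infty\}$ is open and nonempty. Let $b\in B^\circ$ be in its closure. Over a small ball $B_1\ni b$ choose a fiberwise uniformization $\Theta:B_1\times\bC^n\to\pi^{-1}(B_1)$ with $\Theta(B_1\times\Delta_\varepsilon^n)\subset G_\infty$. Take an affine disc $\phi:\overline\Delta\to B_1$ centered at $b$ which maps an open boundary arc $J$ into $\Omega$. Given $z\in\bC^n$, Runge's theorem provides a polynomial map $\psi$ with $\psi(0)=z$ and $\psi(\partial\Delta\setminus J)\subset\Delta_\varepsilon^n$. The disc $\Theta\circ(\phi,\psi)$ has boundary in $G_\infty$, so $\Theta(b,z)\in G_\infty$. Hence $\Omega=B^\circ$, and Lemma~\ref{lem:limit} finishes the proof.
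\end{proof}

\section{Real necks from degenerations}\label{sec:degen}

Fix a connected component $\mathfrak M$ of the moduli space of marked hyperk\"ahler manifolds, with lattice $\Lambda$ of rank $b_2\geq5$. Its period map is surjective, and its stabilizer $\Mon$ has finite index in $\Ort(\Lambda)$; see \cite{Mar} and \cite{V1}.

\subsection{Two fibrations}
We use two results. First, there is a constant $c_0$, depending only on $\mathfrak M$, such that the K\"ahler cone equals the positive cone whenever $\NS$ has no class with $-c_0\leq q<0$ \cite{AV1,AV2}. Second, a nontrivial nef line bundle with $q=0$ is semiample and defines a Lagrangian fibration \cite{EM,OAI2}.

\begin{lem}\label{lem:two}
Let $K\subset\Lambda_\bQ$ be a nondegenerate isotropic subspace of dimension at least four. Then $K$ contains a hyperbolic plane $\Pi$ such that every member of $\mathfrak M$ with $\NS_\bQ=\Pi$ has two Lagrangian fibrations with finite product map. These members are Oka.
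\end{lem}

\begin{proof}
Choose isotropic $e,e^*\in K\cap\Lambda$ with $m=q(e,e^*)\neq0$. Their orthogonal complement in $K\cap\Lambda$ has rank at least two. The nonzero values of a nonconstant integral polynomial have infinitely many prime divisors. So for arbitrarily large primes $p$, this complement contains a primitive vector $k$ with $p\mid q(k)\neq0$. Put
\[
e'=2m(e+k)-q(k)e^*,\qquad \Pi=\bQ e+\bQ e'.
\]
Then $q(e')=0$ and $q(e,e')=-mq(k)$. For large $p$ the vectors $e,e'$ are independent modulo $p$. Hence $p$ divides every value of $q$ on $\Pi\cap\Lambda$. Take $p>c_0$. If $\NS_\bQ=\Pi$, then after changes of sign $e$ and $e'$ are nef and $e+e'$ is ample. They define the two fibrations. At a general point the smooth fibers are transverse, and their Hamiltonian flows give two transverse cores, as in \cite[\S3]{XZ}. Apply Theorem~\ref{thm:LAP}.
\end{proof}

\subsection{A maximal degeneration}

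\begin{prop}\label{prop:degen}
Let $b_2\geq7$, and let $v\in\Lambda$ satisfy $q(v)>0$. Suppose that $v^\perp\otimes\bQ$ contains two orthogonal hyperbolic planes. Then some $(X_0,\sigma_0)$ in $\mathfrak M$ with $[\im\sigma_0]\in\bR_{>0}v$ satisfies the hypotheses of Proposition~\ref{prop:neck}.
\end{prop}

\begin{proof}
\emph{Step 1: the family.} Choose rational isotropic $f,f^*\perp v$ with $q(f,f^*)=1$. By Witt's theorem, Lemma~\ref{lem:two} applies to $K=\{v,f,f^*\}^\perp$ and gives a plane $\Pi$. For real $x\in K_\bR\cap\Pi^\perp$ and $\im z>0$ put
\begin{equation}\label{eq:orbit}
\sigma(z)=f^*+x+zv-\tfrac12\bigl(q(x)+z^2q(v)\bigr)f .
\end{equation}
Write $\ell=\im z$. We have $q(\sigma(z))=0$ and $q(\sigma(z),\overline{\sigma(z)})=2\ell^2q(v)$. Moreover $\im\sigma(i\ell)=\ell v$. These periods lie in one component $\mathcal D_\Pi$ of the period domain of $\Pi^\perp$.

A very general member over $\mathcal D_\Pi$ has two fibrations, and they deform locally over $\mathcal D_\Pi$ \cite{Mat}. Embed this member in a product of three projective spaces, using the two fibrations and a very ample bundle. The Hilbert scheme then gives an algebraic family carrying both fibrations, with finite product map, whose period map $Z\to\Gamma_\Pi\backslash\mathcal D_\Pi$ is dominant. Here $\Gamma_\Pi$ is a neat subgroup of finite index in the pointwise stabilizer of $\Pi$ in $\Mon$, and we have passed to a finite cover of the base. The period map is algebraic \cite{Bor}. After cutting down and shrinking $Z$, it is finite \'etale over a Zariski-open set.

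We have $\sigma(z)=e^{zM}\sigma(0)$ for the rational nilpotent map $M(y)=q(y,f)v-q(y,v)f$. So for some $k_0\geq1$, the curve \eqref{eq:orbit} descends to a map to $\Gamma_\Pi\backslash\mathcal D_\Pi$ in the variable $s=e^{2\pi iz/k_0}$. It extends across $s=0$ to the Baily--Borel compactification \cite{Bor}. The union of these curves over all real $x$ lies in no complex hypersurface. For general $x$, a small punctured disc therefore lies in our Zariski-open set. After increasing $k_0$ it lifts to $Z$, and the lift extends to a compactification of $Z$.

We obtain a projective family over a disc whose fibers $X_s$, $s\neq0$, belong to $\mathfrak M$, carry symplectic forms $\sigma_s$ of class $\sigma(z)$, and have two fibrations. It suffices to show that each fibration has a real neck for all small $s$, and then to take $z=i\ell$.

\emph{Step 2: the action forms are logarithmic.} Fix one fibration. Pass to a level three cover of the smooth locus of its relative base, compactify over the disc and resolve. We get a manifold $\mathcal B$ of dimension $n+1$, projective over the disc, with fibers $B_s$. It contains a simple normal crossing divisor, including $B_0$, outside which the fibration is smooth and around which the local monodromies are unipotent.

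Cover $B_0$ by finitely many small polydiscs with coordinates $c_0,\dots,c_n$, in which the divisor lies in $\{c_0\cdots c_n=0\}$ and $s=\prod c_i^{m_i}$ with $m_i\geq0$. We use the nilpotent orbit theorem in weight one \cite{Sch}. In each polydisc there is a monodromy invariant basis $a_1,\dots,a_n$ of a primitive isotropic sublattice. The corresponding normalized period matrix is
\[
\tau=\sum_i\frac{\log c_i}{2\pi i}M_i+\text{holomorphic},
\]
with real $M_i\geq0$, and $\im\tau$ is bounded below by a positive definite matrix. The action forms $\alpha_j$ are holomorphic relative $1$-forms outside the divisor.

Let $\omega_X$ be the Fubini--Study form of the family and $\omega_B$ a K\"ahler form on $\mathcal B$. By Riemann's bilinear relations, up to positive constants, the fiber integrals of $\sigma_s\wedge\bar\sigma_s\wedge\omega_X^{n-1}$ and of $(\sigma_s\wedge\bar\sigma_s)^n$ are
\begin{equation}\label{eq:push}
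\sum_{j,k}\im\tau_{jk}\;i\alpha_j\wedge\bar\alpha_k
\qquad\text{and}\qquad
\det(\im\tau)\,|\alpha_1\wedge\dots\wedge\alpha_n|^2 .
\end{equation}
The integral of $\sigma_s\wedge\bar\sigma_s\wedge\omega_X^{n-1}\wedge\omega_B^{n-1}$ over a smooth model of the pulled-back fiber is a cohomological pairing. By \eqref{eq:orbit} it is $O(\ell^4)$. Hence the squared $L^2$ norm of $\alpha_j$ on $B_s$, in each polydisc, is $O(\ell^4)$.

It follows that $\alpha_j$ has no pole along the hyperplanes $c_i=0$ with $m_i=0$. Near a general point of a hyperplane with $m_i>0$, the mean value inequality bounds its coefficients by $C(\log|c_i|)^2$, so they extend as well. By Hartogs' theorem, $\alpha_j$ is a section of the free sheaf generated by $d\log c_0,\dots,d\log c_n$ modulo $d\log s$.

\emph{Step 3: a corner of maximal volume.} We count volumes as in \cite{BJ}. Write $\alpha_1\wedge\dots\wedge\alpha_n$ as $\varphi$ times a generator of the top exterior power of that sheaf. The holomorphic function $\varphi$ has no zeros off the coordinate hyperplanes. So it is a unit times $\prod c_i^{d_i}$, where $d_i\geq0$, and $d_i>0$ if $m_i=0$. Put $y_i=-\log|c_i|$. By \eqref{eq:push}, the volume of the part of $X_s$ over the polydisc is at most
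\[
C\int_{\{y\geq0,\ \sum m_iy_i=-\log|s|\}}e^{-2\sum d_iy_i}(1+|y|)^n\,dy .
\]
If some $d_i$ is positive, this is $O(\ell^{2n-1})$. Indeed, once the exponentially damped variables are fixed, the others range over a simplex of dimension at most $n-1$ and size $O(\ell)$. But Fujiki's relation shows that the total volume is a positive multiple of $\ell^{2n}$. Therefore in some polydisc $\varphi$ is a unit and all $m_i$ are positive.

\emph{Step 4: the neck.} In this polydisc $\alpha_j=\sum_{k=1}^n\lambda_{jk}(c)\,d\log c_k$, with $\lambda$ holomorphic and $\lambda(0)$ invertible. Let $O_s\subset B_s$ be defined by
\[
\Bigl|\log|c_k|-\frac{\log|s|}{\sum m_i}\Bigr|<1,\qquad 1\leq k\leq n .
\]
It fibers properly over a cube, with fibers finite unions of tori, and all the $c_i$ tend to zero on it as $s\to0$. A loop $\gamma\subset O_s$ can be transported continuously with $z$. Up to sign, $\oint_\gamma\alpha_j$ is the period of $\sigma(z)$ on the $2$-torus swept out by $a_j$ over a lift of $\gamma$. By \eqref{eq:orbit}, it is a polynomial in $z$ with real coefficients. It converges to $\sum_k\lambda_{jk}(0)\oint_\gamma d\log c_k$ as $\ell\to\infty$, so it is a real constant.

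Thus $\lambda(0)$ is purely imaginary and $\im\alpha$ is exact on $O_s$. On each component it has a primitive $\mu$ which differs from $\im\lambda(0)\cdot(\log|c_k|)_k$ by a function tending to zero. For small $s$, the submersion $\mu$ is therefore proper over a small ball. This is a real neck.
\end{proof}

\section{Maximal Picard number}\label{sec:max}

A rational period plane has a closed orbit, so deformation gives no information about it. We use instead the following observation.

\begin{lem}\label{lem:elliptic}
A projective manifold $X$ dominated by a product of elliptic curves is Oka.
\end{lem}

\begin{proof}
Let $\phi:E_1\times\dots\times E_m\dashrightarrow X$ be dominant. Its indeterminacy locus has codimension at least two. So at a general point $p$, the map $\phi$ is submersive, and it is holomorphic near each of the $m$ coordinate curves through $p$. Compose a local section of $\phi$ with translations along these curves and with $\phi$. This shows that $\phi(p)\in G_X$, and Theorem~\ref{thm:LAP} applies.
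\end{proof}

\begin{prop}\label{prop:max}
Let $X$ be as in Theorem~\ref{thmA}, with $P_X$ rational. Then $X$ is dominated by a product of elliptic curves.
\end{prop}

\begin{proof}
The manifold $X$ is projective. For K3 surfaces of Picard number $20$ and abelian surfaces of Picard number $4$, the domination is classical \cite{SI,Shi,SM}. So let $n\geq2$. We show that $X$ is dominated by an abelian variety isogenous to $S^n$, or by $S^n$ itself, for such a surface $S$.

The lattice $H^2(X,\bZ)$ has a summand $U_1\oplus U_2\oplus U_3$, where each $U_i$ is a copy of the unimodular hyperbolic plane $U$. Identify $U_i\oplus U_j$ with the integral $2\times2$ matrices. The action of $\SL_2(\bZ)^2$ moves any of its vectors into $U_j$. Given an integral basis of $P_X$, we can therefore move the first vector into $(U_1\oplus U_2)^\perp$, and then the second into $U_1^\perp$ while fixing the first. Hence $\NS(X)$ contains a copy of $U$.

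There is a canonical orbit of primitive embeddings of $H^2(X,\bZ)$ in the Mukai lattice $\widetilde\Lambda$, compatible with parallel transport \cite[Cor.~9.5]{Mar}, \cite[Th.~4.9]{Wie}. The complement is generated by a vector $u$ with $u^2=2n-2$ in the K3 series and $u^2=2n+2$ in the Kummer series. Extend the Hodge structure by declaring $u$ to be algebraic. Any algebraic copy of $U$ in $\widetilde\Lambda$ identifies $\widetilde\Lambda$ with the Mukai lattice of a K3 or abelian surface $S$ of maximal Picard number.

Suppose that $u$ becomes a Mukai vector of sheaves on $S$. Let $Y$ be their moduli space for a generic polarization, or its Albanese fiber in the abelian case \cite{Yos}. We claim that $X$ is birational to $Y$. We have a Hodge isometry $g:H^2(X,\bZ)\to H^2(Y,\bZ)$ compatible with the embeddings. If $h$ is a parallel transport operator, $h^{-1}g$ acts as $\pm1$ on the discriminant group. Compose $g$ with $\pm1$ and with an isometry of $U\subset\NS(X)$. We can then arrange that $h^{-1}g$ acts trivially on this group, has determinant one, and preserves the orientation of positive $3$-planes. Such an isometry lies in $\Mon$ \cite[Lem.~9.2]{Mar}, \cite[Th.~1.4]{Mar2}. The claim follows from the Torelli theorem \cite[Th.~1.3]{Mar}.

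If $u$ has product one with an algebraic isotropic class, the two span a copy of $U$. Using that copy we get $u=(1,0,-u^2/2)$. So $X$ is birational to $S^{[n]}$ or to $K_n(S)$, and it is dominated by $S^n$.

Otherwise use the copy of $U$ in $\NS(X)$. Then $u=(0,C,0)$ with $C$ primitive, and we may take $C$ nef after reflections and a change of sign. No isotropic class has product one with $C$. So $|C|$ is base point free of dimension $n$, and its general member is smooth and connected \cite[Ch.~2]{Huy}, \cite[\S10.1]{BL}. Tensoring by an ample bundle, we may replace $u$ by $(0,C,\chi)$ with $\chi\neq0$. This is the Mukai vector of line bundles of some degree $\delta$ on these curves. Choose nonzero integers $k_1,\dots,k_n$ with sum $\delta$. General points $p_1,\dots,p_n\in S$ lie on a unique $C'\in|C|$, and we put
\[
\mathcal L(p)=\mathcal O_{C'}(k_1p_1+\dots+k_np_n).
\]
If $S$ is K3, then $C'$ has genus $n$, and $\mathcal L:S^n\dashrightarrow Y$ is dominant.

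If $S$ is abelian, $Y$ consists of the sheaves supported on members of $|C|$ whose remaining Albanese coordinate $\Sigma\in S$ vanishes. The map $\Sigma\circ\mathcal L$ extends to $S^n$. Tensoring by $\lambda\in\Pic^0(S)$ adds $\psi(\lambda)$ to $\Sigma$, where $\psi$ is an isogeny. A component of $\{(p,\lambda)\mid\Sigma\mathcal L(p)+\psi(\lambda)=0\}$ is thus an abelian variety isogenous to $S^n$. It maps to $Y$ by $\mathcal L(p)\otimes\lambda$. This map is dominant, because $C'$ generates the $n$-dimensional abelian variety $\Pic^0(C')/\Pic^0(S)$.
\end{proof}

\section{The period domain and the main theorems}\label{sec:periods}

Equal periods only give bimeromorphic manifolds. To obtain isomorphisms we carry a K\"ahler class along the orbit, using horocycles as in Verbitsky's work \cite{V2}.

\begin{lem}\label{lem:orbit}
Let $X$ and $(X_0,\sigma_0)$ belong to $\mathfrak M$, with $b_2\geq5$.
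\begin{enumerate}
\item If $P_X\cap\Lambda_\bQ=0$, then $X\simeq X_t$ for arbitrarily small $t$.
\item If $P_X\cap\Lambda_\bQ=\bQ v$ with $v\neq0$, and $[\im\sigma_0]\in\bR_{>0}v$, then $X\simeq X_t$ for arbitrarily small $t$ with $\im t=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathbf G$ be $\SO^0(\Lambda_\bR)$ in case (1) and $\SO^0(v^\perp)$ in case (2). It contains the lattice $\Gamma=\Mon\cap\mathbf G$ and the group $H=\SO^0(P_X^\perp)$. By Ratner's theorem \cite{Rat2}, $\overline{\Gamma H}=\Gamma H'$ for a connected group $H'\supset H$ in which $\Gamma\cap H'$ is a lattice. The connected groups strictly between $H$ and $\SO^0(\Lambda_\bR)$ are $H\times\SO(P_X)$ and the $\SO^0(y^\perp)$ with $0\neq y\in P_X$ \cite[\S2]{V2}. By Borel density, $H'\neq\mathbf G$ would make $P_X$ rational, or in case (1) a line in it. Hence $\Gamma H$ is dense in $\mathbf G$.

The K\"ahler cone of $X$ is cut out of the positive cone by classes of curves \cite{Bou}. Since $P_X$ is not rational, there is a nonzero $y\in P_X^\perp$ orthogonal to $\NS(X)$. For a general K\"ahler class $\omega_1$, we can scale $y$ so that $\omega_1+y$ is a nonzero boundary point of the positive cone. The translate of the K\"ahler cone by $y$ is a neighborhood of this point, and its intersection with the positive cone consists of K\"ahler classes. So the K\"ahler cone contains a horoball at every point of an open subset of the sphere at infinity.

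For a unipotent one-parameter subgroup $\mathbf U\subset H$, we have $\overline{\Gamma\mathbf U}=\Gamma H_{\mathbf U}$, where $H_{\mathbf U}\supset\mathbf U$ belongs to a fixed countable family of closed connected subgroups \cite{Rat1,Rat2}. Consider those $\mathbf U$ whose fixed point at infinity lies in our open set. By Baire's theorem, one group $H_{\mathbf U}$ contains an open set of them. Their generators span the simple Lie algebra of $H$, so $H_{\mathbf U}\supset H$. For this $\mathbf U$, the set $\Gamma\mathbf U$ is dense in $\mathbf G$. As $\mathbf U$ preserves horoballs at its fixed point, there is a class $\omega$ such that $\mathbf U\omega$ consists of K\"ahler classes.

Let $\omega_0$ be a K\"ahler class on $X_0$ with $q(\omega_0)=q(\omega)$. Scale the symplectic class $\sigma$ of $X$ so that it has the same norm as $\sigma_0$, and so that $\im\sigma=[\im\sigma_0]$ in case (2). The frames $(\sigma,\omega)$ and $([\sigma_0],\omega_0)$ have the same orientation, since both come from $\mathfrak M$. They therefore differ by an element of $\mathbf G$. Choose $\gamma_k\in\Gamma$ and $u_k\in\mathbf U$ with $\gamma_k\sigma\to[\sigma_0]$ and $\gamma_ku_k\omega\to\omega_0$. Put $t_k=\gamma_k\sigma-[\sigma_0]$; in case (2) we have $\im t_k=0$. The class $\gamma_ku_k\omega$ has type $(1,1)$ on $X_{t_k}$ and is close to $\omega_0$, so it is K\"ahler for large $k$. Thus $\gamma_k$ is a parallel transport Hodge isometry taking a K\"ahler class to a K\"ahler class. The Torelli theorem \cite[Th.~1.3]{Mar} gives $X\simeq X_{t_k}$.
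\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
(1) By Meyer's theorem $\Lambda_\bQ$ is isotropic, so Lemma~\ref{lem:two} gives a plane $\Pi$. A very general period orthogonal to $\Pi$ has $\NS_\bQ=\Pi$ and contains no nonzero rational vector. The corresponding manifold is Oka. By Lemma~\ref{lem:orbit}(1), it occurs arbitrarily near every point of every local Kuranishi space of $\mathfrak M$. The Oka locus is $G_\delta$ by L\'arusson's theorem \cite[Cor.~8]{Lar}.

(2) Let $v\in\Lambda$ span $P_X\cap\Lambda_\bQ$. The space $v^\perp\otimes\bQ$ has signature $(2,b_2-3)$ and dimension at least seven. Two applications of Meyer's theorem show that it contains two orthogonal hyperbolic planes. Take $X_0$ from Proposition~\ref{prop:degen}. Then $X$ is Oka by Proposition~\ref{prop:neck} and Lemma~\ref{lem:orbit}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Each of the deformation types contains a manifold $X_0$ as in Proposition~\ref{prop:flat}. If $P_X\cap\Lambda_\bQ=0$, then $X$ is Oka by that proposition and Lemma~\ref{lem:orbit}(1).

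Suppose that $P_X\cap\Lambda_\bQ=\bQ v$ with $v\neq0$. Here $b_2\geq7$ and $\Lambda$ contains $U^{\oplus3}$. By Witt's theorem, $v^\perp\otimes\bQ$ contains two orthogonal hyperbolic planes. We conclude by Propositions~\ref{prop:degen} and~\ref{prop:neck} and Lemma~\ref{lem:orbit}(2).

If $P_X$ is rational, we apply Proposition~\ref{prop:max} and Lemma~\ref{lem:elliptic}.
\end{proof}

\end{document}
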